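# Global minimizers of the Ohta–Kawasaki energy on large tori are lamellar near symmetric composition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every global minimizer of the Ohta–Kawasaki diblock copolymer energy is exactly one-dimensional and periodic on every sufficiently large flat torus of dimension two or three, provided the interfaces are thin and the volume fraction is close to one half. The thresholds do not depend on the torus, and no commensurability is assumed. The result covers both the diffuse-interface functional and its sharp-interface limit. We also prove a quadratic stability estimate that is uniform in the volume.

## 1. Results

Let $\mathbb T=\mathbb R^n/\Gamma$ be a flat torus, let $\langle\cdot\rangle$ denote the average over it, and let $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\mathbb Z\}$. The Ohta–Kawasaki energy [OK] per unit volume is
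$$E_{\varepsilon,\gamma}(u)=\langle e_\varepsilon(u)\rangle+\gamma\sum_{k\in\Gamma^*\setminus\{0\}}\frac{|\hat u_k|^2}{|k|^2},\qquad e_\varepsilon(u)=\frac\varepsilon2|\nabla u|^2+\frac{(1-u^2)^2}{2\varepsilon}.$$
It is minimized under the constraint $\langle u\rangle=m$. For $\varepsilon=0$ we take $u\in BV(\mathbb T;\{\pm1\})$ and $e_0(u)=\frac23|Du|$. Since
$$E_{\varepsilon,\gamma}(u)=L^{-1}E_{\varepsilon/L,\,\gamma L^3}(u(L\,\cdot)),\tag{1.1}$$
we may normalize $\gamma=8$. The optimal layer width for $\varepsilon=m=0$ is then $1$.

The model was introduced to explain periodic patterns, and the basic question is whether its global minimizers are periodic. Choksi and Peletier discuss this question in [CP, §7]. Their conjecture there on the shape of a single droplet was recently proved in [CG].

**Previous results.** Periodicity is known in one dimension [Mü, RW1, CO]. In higher dimensions, energy is known to be uniformly distributed [ACO, Sp]. Sharp-interface minimizers are lamellar for weak nonlocal interaction [ST, AFM] and on thin domains [MS].

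For other kernels, with fast decay and near a critical coupling, exact stripes have been obtained in anisotropic models [GS, DR1]. These results include diffuse interfaces [DKR] and volume constraints [DR2]. An isotropic model of that kind is treated in [DR3].

The best result for the Ohta–Kawasaki energy itself is Reggiani's [Re]. For $2\le n\le7$ he proves that the minimizers are lamellae under three conditions: $\varepsilon=0$, $m=0$, and the domain exactly fits the optimal width. His comparison is an equality on lamellae only under these conditions. We remove all three in the physical dimensions.

Let $E_{\rm lam}(L)$ be the minimum of $E_{\varepsilon,8}$ over even $2L$-periodic functions of one variable with mean $m$. A *lamella* of half-period $L$ is a function $U(\nu\cdot x+a)$, where $|\nu|=1$ and $U$ attains this minimum.

**Theorem 1.** *There is $\delta_0>0$ with the following property. Let $n\in\{2,3\}$, $0\le\varepsilon\le\delta_0$ and $|m|\le\delta_0$. Suppose that every nonzero vector of $\Gamma$ has length at least $1/\delta_0$. Then every minimizer of $E_{\varepsilon,8}$ with mean $m$ is a lamella, of half-period $L\in[0.9,1.1]$. The minimum equals $\min_{k\in\Gamma^*\setminus\{0\}}E_{\rm lam}(\pi/|k|)$.*

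On the unit torus this applies to $E_{\varepsilon,\gamma}$ whenever $\gamma\ge8\delta_0^{-3}$, $\varepsilon\gamma^{1/3}\le2\delta_0$ and $|m|\le\delta_0$. For the sharp-interface functional of [CP] it gives an explicit solution.

**Corollary.** *Let $n\in\{2,3\}$, $|M-\frac12|\le\delta_0/2$ and $\gamma\ge24\delta_0^{-3}$. The minimizers of $\operatorname{Per}(A)+\gamma\|1_A-M\|_{H^{-1}}^2$ among sets $A\subset\mathbb R^n/\mathbb Z^n$ of volume $M$ are exactly the translates of $\{x:a\cdot x\in[0,M]+\mathbb Z\}$, where $a\in\mathbb Z^n\setminus\{0\}$ minimizes*
$$2|a|+\frac{\gamma M^2(1-M)^2}{12|a|^2}.$$

Let $L_*$ minimize $E_{\rm lam}$ on $[0.9,1.1]$, and let $U_*$ be a corresponding profile.

**Theorem 2.** *There are $\delta_0,c>0$ such that, for $0\le\varepsilon\le\delta_0$ and $|m|\le\delta_0$, every $u$ with mean $m$ on any three-dimensional flat torus satisfies*
$$E_{\varepsilon,8}(u)\ge E_{\rm lam}(L_*)+c\,\Big\langle\min_{\nu,a}\Big(\int_{B_1(x)}|u(y)-U_*(\nu\cdot y+a)|\,dy\Big)^2\Big\rangle_x .$$

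Lower dimensions are included by adding dummy variables. In particular, $E_{\rm lam}(L_*)$ is the exact ground-state energy density in the thermodynamic limit.

The constant $\delta_0$ comes from compactness and is not explicit. We do not address the droplet phases expected at small volume fraction.

**Method.** Lamellae can be bent at arbitrarily small cost per unit volume. A perturbation argument that is uniform in the volume therefore cannot compare $u$ with a single lamella.

We localize Reggiani's inequality (§3) and attach a lamella to each point of space (§4). Expanding the energy about it leaves a coercive remainder (§5). The first-order terms add up to a divergence, a stress term and a small quadratic error (§6). This gives Theorem 2.

On an incommensurate torus the layers are strained, and stretched layers tend to buckle (the Helfrich–Hurault instability; compare [RW2]). In §8 we show that some flat lamella always beats a buckled one. This rests on a numerical inequality between the bending and compression moduli, $\frac7{120}>\frac1{2\pi^2}$.

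We use the Modica–Mortola compactness and $\Gamma$-convergence theorem for $e_\varepsilon\to e_0$, with or without prescribed mean [Mo], and the Littlewood–Paley inequality.

## 2. One-dimensional estimates

By (1.1) we may give the reference lamella half-period $1$ and let $\gamma$ vary. In §§2–6 we take $n=3$ and, unless stated otherwise, $\varepsilon>0$. The parameter $p=(\varepsilon,m,\gamma)$ is close to $p_0=(0,0,8)$. We write $E=E_{\varepsilon,\gamma}$, and $U$ minimizes $E$ among even $2$-periodic functions with mean $m$. Its *stress* is
$$\beta=\tfrac{d}{dt}\big|_{t=0}E\big(U((1+t)\,\cdot)\big).$$
The energy of a periodic function is always averaged over its own period. Constants do not depend on $p$, $U$, the torus or the competitor. The symbol $o(1)$ refers to $p\to p_0$ and is uniform in the same sense.

Put
$$\Theta(v)=v-\tfrac{v^3}3,\qquad\tilde\Theta(v)=\int_0^v|1-t^2|\,dt,\qquad q_s(t)=\tanh\tfrac{t-s}\varepsilon .$$

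**Lemma 1.** *Let $v\in H^1(I)$ vanish at a point $s$ of the interval $I$, and let $f=\varepsilon v'-(1-v^2)$. If $\|f\|_2^2\le c\varepsilon$, then*
$$|v(t)-q_s(t)|\le\frac4\varepsilon\int_Ie^{-|t-t'|/\varepsilon}|f(t')|\,dt' .$$

*Proof.* The difference $\zeta=v-q_s$ solves $\varepsilon\zeta'+(2q_s+\zeta)\zeta=f$ with $\zeta(s)=0$. Variation of constants gives the estimate as long as $|\zeta|\le1$. The estimate gives $|\zeta|\le4\varepsilon^{-1/2}\|f\|_2\le\frac12$, so it holds on all of $I$. ∎

At $p_0$, a single jump in $(0,1)$ gives energy $2$, and more jumps give at least $\frac83$. Hence, after translating $U$ by $1$ if necessary,
$$U\to U_0:=-\operatorname{sign}\cos\pi t\ \text{ in }L^1(0,1),\qquad\int_0^1e_\varepsilon(U)\to\tfrac43 .$$
Let $\phi$ be the periodic solution of $-\phi''=U-m$ with mean zero, and let $\mu_0$ be the Lagrange multiplier. With $r=\varepsilon U'-(1-U^2)$ and $b=\mu_0-2\gamma\phi$, the Euler–Lagrange equation reads
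$$2Ur-\varepsilon r'=\varepsilon b.\tag{2.1}$$
Let $J=\{|t-\frac12|\le\frac78\}$.

**Lemma 2.** *The function $U$ has a zero $t_0\to\frac12$. On $J$ we have $|r|+|U-q_{t_0}|\le C\varepsilon$ and $|r'|\le C$. Moreover $\mu_0\to0$, and $b$ converges in $C^1$ to a function $b_0$ that vanishes on $\frac12+\mathbb Z$.*

*Proof.* Since $\int_0^1|\tilde\Theta(U)'|\le\frac43+o(1)$, we have $U(0)\to-1$ and $U(1)\to1$. Thus
$$\int_0^1\frac{r^2}{2\varepsilon}=\int_0^1e_\varepsilon(U)-[\Theta(U)]_0^1\to0 .$$
By Lemma 1 and evenness, $U-q_{t_0}\to0$ uniformly on $\{|t-\frac12|\le\frac{15}{16}\}$.

The function $\frac\varepsilon2U'^2-\frac1{2\varepsilon}(1-U^2)^2$ tends to $0$ in $L^1(0,1)$ and has derivative $-bU'$. Also $U'\to2\delta_{1/2}$ in distributions on $(0,1)$, and $\phi$ converges in $C^1$ to a function that vanishes at $\frac12$. Hence $\mu_0\to0$, and the claim on $b$ follows.

Integrate (2.1) towards $t_0$, starting from points near $\frac12\pm\frac{15}{16}$ where $|r|\le C$. In this direction the homogeneous solution decays at least like $Ce^{-|t-t'|/\varepsilon}$. This gives $|r|\le C\varepsilon$ on $J$. The other bounds follow from (2.1) and Lemma 1. ∎

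In particular $|U'|\le C+C\varepsilon^{-1}e^{-|t-t_0|/\varepsilon}$ on $J$, so $U'$ is bounded in $L^1(0,2)$. Define
$$\varpi(t)=\exp\Big(-\frac2\varepsilon\int_{t_0}^tU\Big),\qquad\Upsilon(t_0+\varepsilon t)=\varepsilon\cosh^2t\int_t^\infty\frac{t'\,dt'}{\cosh^2t'} .$$
Then $\Upsilon\asymp|t-t_0|+\varepsilon$ and $2q_{t_0}\Upsilon-\varepsilon\Upsilon'=t-t_0$. The function $\eta_s=q_{t_0+s}-q_{t_0}$ satisfies $\varepsilon\eta_s'+2q_{t_0}\eta_s+\eta_s^2=0$. Therefore
$$\int_{\mathbb R}\eta_s=-2s,\qquad\int_{\mathbb R}\Upsilon\eta_s^2=-\int_{\mathbb R}(t-t_0)\eta_s=s^2.\tag{2.2}$$
These identities hold whatever the ratio of $s$ to $\varepsilon$.

**Lemma 3.** *Let $\sigma\in C^1$ be supported in $J$, with $\int\sigma\varpi=0$. Then $2UY-\varepsilon Y'=\sigma$ has a unique compactly supported solution. It is supported in the convex hull of $\operatorname{supp}\sigma$, and*
$$|Y|\le C\|\sigma\|_\infty,\qquad|Y|/\Upsilon+|Y'|\le C\|\sigma\|_{C^1}.$$
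*If $\sigma$ is bounded in $C^1$ and converges to $\sigma^0$ in $C^1$ near $\frac12$, then $Y(t)/\Upsilon(t)\to(\sigma^0)'(\frac12)$ as $(p,t)\to(p_0,\frac12)$.*

*Proof.* We have $\varepsilon\varpi(t)Y(t)=\int_t^\infty\sigma\varpi=-\int_{-\infty}^t\sigma\varpi$. Use the first formula for $t\ge t_0$ and the second for $t\le t_0$. By Lemma 2,
$$\frac{\varpi(t')}{\varpi(t)}=\frac{\cosh^2((t-t_0)/\varepsilon)}{\cosh^2((t'-t_0)/\varepsilon)}\,e^{O(|t-t'|)} .$$
This gives the first bound, for which continuity of $\sigma$ suffices.

Orthogonality gives $|\sigma(t_0)|\le C\varepsilon\|\sigma'\|_\infty$, hence the bound on $Y/\Upsilon$. The derivative $Y'$ solves the same equation with the bounded source $\sigma'-2U'Y$.

Under the last hypothesis, orthogonality and the evenness of $\cosh$ give $\sigma(t_0)=o(\varepsilon)$. So $\sigma(t)=(\sigma^0)'(\frac12)(t-t_0)+o(|t-t_0|+\varepsilon)$, and the limit follows from the formula for $Y$. ∎

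By (2.1), the lemma applies to $Y$ equal to a cutoff of $r/\varepsilon$. So on $\{|t-\frac12|\le\frac34\}$,
$$|r|\le C\varepsilon\Upsilon,\qquad|r'|\le C\varepsilon,\qquad\frac r{\varepsilon\Upsilon}\to b_0'(\tfrac12)\ \text{ as }(p,t)\to(p_0,\tfrac12).\tag{2.3}$$

For $v\in H^1(0,1)$ with $|v|\le2$, put $\eta=v-U$ and $f=\varepsilon\eta'+v^2-U^2$. Define
$$A=\int_0^1\frac{f^2}\varepsilon,\qquad H=\int_0^1|\tilde\Theta(v)-\tilde\Theta(U)|,\qquad\bar s=-\frac34\int_0^1\big(\Theta(v)-\Theta(U)\big).$$
Note that $|\bar s|\le H$ and $c\|\eta\|_2^2\le H\le C\|\eta\|_1$.

**Lemma 4.** *We have*
$$\|1-v^2\|_2\le\sqrt\varepsilon\Big(\sqrt{4/3}+o(1)+\sqrt A\Big),\qquad\int_{\frac14\le|t-\frac12|\le\frac12}(v^2-U^2)^2\le C\varepsilon(A+H^2).\tag{2.4}$$
*There is a decomposition $\eta=\eta_s+\zeta$ such that, for every $\delta>0$ and $\varepsilon\le c\delta$,*
$$|s-\bar s|^2+\|\zeta\|_2^2\le\delta(A+H^2)+C_\delta H^4.\tag{2.5}$$

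*Proof.* For the first bound, multiply $1-v^2=\varepsilon v'-r-f$ by $(1-v^2)/\varepsilon$ and integrate, using $|\Theta|\le\frac23$ on $[-2,2]$.

Fix a small $c_0>0$. If $A+H^2\ge c_0$, the second bound follows from the first. In this case take $s=0$. The left side of (2.5) is then at most $CH\le\delta c_0+C_\delta H^4$.

If $A+H^2<c_0$, then $\tilde v=q_{t_0}+\eta$ has a zero $t_0+s$ with $|s|\le\frac18$, and
$$\varepsilon\tilde v'-(1-\tilde v^2)=f-2(U-q_{t_0})\eta .$$
Lemma 1 gives $\|\zeta\|_2^2\le C\varepsilon A+C\varepsilon^2\|\eta\|_2^2$. Since $\|\eta_s\|_2^2\le Cs^2/\varepsilon$, we get $\|\zeta\|_2^2\le C\varepsilon(A+s^2)$. Also $\bar s=s+O(\varepsilon|s|+\|\zeta\|_2)$. So the left side of (2.5) is at most $C\varepsilon(A+H^2)$. The second bound in (2.4) follows because $|\eta_s|\le C\varepsilon|s|$ on its domain of integration. ∎

**Slicing.** Write $y=(y_1,y')\in\mathbb R\times\mathbb R^2$, and set
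$$I_j=[j,j+1],\qquad\Sigma_j=\{y_1=j+\tfrac12\},\qquad\partial_{(j)}=(-1)^j\partial_1 .$$
Let $V(y)=U(y_1)$, let $u\in H^1_{\rm loc}$ with $|u|\le2$, and put $\eta=u-V$. Reflections in the integers carry the preceding results to layer $j$. They give functions $\varpi_j$, $\Upsilon_j$ and
$$r_j=\varepsilon\partial_{(j)}V-(1-V^2),\qquad f_j=\varepsilon\partial_{(j)}\eta+u^2-V^2=\varepsilon\partial_{(j)}u-(1-u^2)-r_j .$$
For each $j$, the quantities $A,H,\bar s$ are now functions of $y'$. Put $\tau=\varepsilon\int_{I_j}|\nabla'u|^2dy_1$. By (2.4),
$$\max\big(|\nabla'H|,\tfrac43|\nabla'\bar s|\big)\le\int_{I_j}|1-u^2||\nabla'u|\le\Big(\sqrt{4/3}+o(1)+\sqrt A\Big)\sqrt\tau.\tag{2.6}$$
As $H$ is bounded, this gives $|\nabla'H^2|\le C(H^2+A+\tau)$. On a unit square $\square$, the embedding $W^{1,1}\subset L^2$ yields
$$\|H\|_{L^4(\square)}^2\le C\int_\square(H^2+A+\tau).\tag{2.7}$$
Interpolate $L^2$ between $L^1$ and $L^4$, and use (2.2) and (2.5). For every $\delta>0$ and all small $\varepsilon$ we obtain
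$$\int_\square\Big[H^2+\Big(\int_{I_j}|\eta|\Big)^2+\int_{I_j}\Upsilon_j\eta^2\Big]\le\delta\int_\square(A+\tau)+C_\delta\|\eta\|_{L^1(I_j\times\square)}^2.\tag{2.8}$$

We also need competitors with nearby periods.

**Lemma 5** (for $\varepsilon\ge0$). *We have $\beta=o(1)$. Given $\delta>0$, if $|t|$ and $|p-p_0|$ are small enough, there is an even periodic function with half-period $(1+2t)^{-1/2}$, mean $m$, and energy at most $E(U)+\beta t+(2+\delta)t^2$.*

*Proof.* Take smooth bumps $\kappa_1,\kappa_2$ of mass one, supported in $(0,\frac14)$ and $(\frac34,1)$. Transport $U|_{(0,1)}$ by the map with derivative $1+t_1\kappa_1+t_2\kappa_2$. A change of variables shows that the mean and the energy converge in $C^3$, as functions of $(t_1,t_2)$, to those obtained from $U_0$.

By the implicit function theorem we can prescribe the mean $m$ and the length $(1+2t)^{-1/2}$. The resulting energy converges in $C^2$ to
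$$\tfrac43(1+2t)^{1/2}+\tfrac23(1+2t)^{-1}=2+2t^2+O(t^3).$$
Its derivative at $0$ is $\beta$, because the family differs from the dilations of $U$ by a variation that preserves period and mean. ∎

## 3. A local sharp-interface inequality

### Reduction to finite range

Fix a smooth radial probability density $\omega$ supported in $B_1$. Let $\alpha$ be the compactly supported smooth probability density with $\hat\alpha=(\hat\omega\,\sin|k|/|k|)^2$. Define
$$K(z)=\frac{1_{\{|z|<1\}}}{8\pi|z|},\qquad\hat g(k)=\cos\frac{|k|}2\,\Big(\frac{ik(1-\hat\alpha)}{|k|^2},\ \hat\alpha\Big).$$
Here $K$ is Reggiani's comparison kernel, and $\hat K=\sin^2(|k|/2)/|k|^2$.

The function $\cos(|k|/2)/|k|^2$ is the transform of $1_{\{|z|>1/2\}}/(4\pi|z|)$. By the mean value property, $g$ is therefore a compactly supported $\mathbb R^4$-valued measure. It is the sum of a bounded function and a bounded density on the sphere $|z|=\frac12$.

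The wave propagator $\mathcal C=\cos(\frac12\sqrt{-\Delta})$ is recovered from $g$ by
$$\mathcal Cw=g_4*w-\operatorname{div}\big((g_1,g_2,g_3)*w\big).\tag{3.1}$$
If $w$ is affine in $y'$, then $\mathcal Cw$ is the average of the two translates of $w$ by $\pm\frac12$ in $y_1$.

Since $\hat\alpha\le1$ and $|k|^2\hat\alpha\le1$,
$$0\le|k|^{-2}-\hat K-|\hat g|^2\le2\hat\alpha/|k|^2.\tag{3.2}$$
The right side vanishes to second order when $|k|$ is a positive multiple of $\pi$. Also $\hat K(0)+|\hat g(0)|^2=\frac54$. Set $\mu=\mu_0+\frac52\gamma m=o(1)$ and
$$F(u)=\big\langle e_\varepsilon(u)+\gamma\,uK*u+\gamma|g*u|^2-\mu u\big\rangle .$$
With $\check g(z)=g(-z)$, we then have
$$b=\mu-2\gamma(K+\check g*g)*V.\tag{3.3}$$

Let $\bar u$ be the truncation of $u$ at $\pm2$. Truncation lowers $\langle e_\varepsilon\rangle$ by at least $c\varepsilon^{-1}\langle|u-\bar u|+|u-\bar u|^2\rangle$. It changes the other terms of $F$ by at most $C\langle|u-\bar u|+|u-\bar u|^2\rangle$. So if $\langle u\rangle=m$,
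$$E(u)-E(U)\ge F(u)-F(U)\ge F(\bar u)-F(U)+\langle(u-\bar u)^2\rangle.\tag{3.4}$$
Until the end of §6 we study $F$ on functions with $|u|\le2$, with no constraint on the mean.

### Localization

A *window* is a smooth radial probability density $\chi\asymp e^{-100|y|}$ with $|\nabla^i\chi|\le C_i\chi$ for all $i$. Constants may depend on the window. We centre it at a point $x$ and still write $\chi$ for $\chi(\cdot-x)$. Define
$$Z(z)=\frac{3z\,(1-|z|^2)_+}{4\pi|z|^3},\qquad\mathcal Q(u)=\iint Q(y,z)\,u(y)u(y+z)\,dz\,dy,$$
$$Q(y,z)=4\big(\chi(y)+\chi(y+z)\big)K(z)+\tfrac13Z(z)\cdot\big(\nabla\chi(y)-\nabla\chi(y+z)\big).$$
The kernel is symmetric in the points $y$ and $y+z$. It and its derivatives in $x$ and $y$ are bounded by $C\chi(y)1_{\{|z|\le1\}}/|z|$.

Since $1/|z'|$ is locally integrable in the plane, for $0<\delta\le1$ we have
$$\iint_{|z|\le\delta}|Q|\,|\eta(y)\eta(y+z)|\le C\delta\sum_j\int_{\Sigma_j}\chi\Big(\int_{I_j}|\eta|\,dy_1\Big)^2.\tag{3.5}$$
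The local energy is
$$\mathcal F_x(u)=\int\chi\big(e_\varepsilon(u)-\mu u+\gamma|g*u|^2\big)+\frac\gamma8\mathcal Q(u)-F(U).$$
As $\int Q\,dx=8K$, we have $\langle\mathcal F_x(u)\rangle_x=F(u)-F(U)$. The sharp-interface version at $p_0$ is
$$\mathcal F^0(w)=\mathcal B(w)+8\int\chi|g*w|^2,\qquad\mathcal B(w)=\frac23\int\chi|Dw|+\mathcal Q(w)-2 .$$

To describe its second variation at $V_0=U_0(y_1)$, put
$$\Phi[V](y)=2\int Q(y,z)V(y+z)\,dz,\qquad\sigma_j^0=\Phi[V_0]-\tfrac23\partial_{(j)}\chi .$$
Let $h=(h_j)$ be displacements of the planes $\Sigma_j$, with $\sum_j\int_{\Sigma_j}\chi(h_j^2+|\nabla h_j|^2)<\infty$. Define the measure $\eta_h=-2\sum_j(-1)^jh_j\,\delta_{\Sigma_j}$ and the form
$$\mathrm{II}(h)=\sum_j\int_{\Sigma_j}\Big(\tfrac23\chi|\nabla h_j|^2-(\partial_{(j)}\sigma_j^0)h_j^2\Big)+\mathcal Q(\eta_h)+8\int\chi|g*\eta_h|^2 .$$
Define also the nonnegative measure
$$\mathfrak m_h=8|g*\eta_h|^2dy+\frac1\pi\sum_j\Big[\int_{|z'|<1}\frac{1-|z'|^2}{|z'|^3}\big(h_j(y'+z')-h_j(y')-z'\cdot\nabla h_j(y')\big)^2dz'\Big]\delta_{\Sigma_j}.$$
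Call $h$ *rigid* if all the $h_j$ equal one affine function of $y'$. Adding a rigid displacement does not change $\mathfrak m_h$.

**Lemma 6.**

*(a) For $w\in BV_{\rm loc}(\mathbb R^3;\{\pm1\})$ we have $\mathcal F^0(w)\ge0$. Equality holds exactly when $w=U_0(\nu\cdot y+a)$ with $|\nu|=1$.*

*(b) We have $\sigma_j^0=0$ on $\Sigma_j$, and $\mathrm{II}(h)\ge\int\chi\,d\mathfrak m_h$.*

*(c) For each $R$ there are $R'$ and $C$ such that, for all $y$,*
$$\inf_{l\text{ rigid}}\sum_j\|h_j-l\|^2_{H^1(\Sigma_j\cap B_R(y))}\le C\,\mathfrak m_h(B_{R'}(y)).$$

*Proof.* (a) One checks that $\operatorname{div}Z=3\delta_0-12K$, where $\delta_0$ here is the Dirac mass, and that $\int|Z\cdot\nu|=1$ for every unit vector $\nu$. So the continuous field $\mathbf v(y)=\int Z(z)w(y+z)\,dz$ has divergence $12K*w-3w$.

Integration by parts and $w^2=1$ give $\mathcal B(w)=\frac23\int\chi\,(|Dw|-\mathbf v\cdot Dw)$. Writing $Dw=\nu|Dw|$, this is
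$$\mathcal B(w)=\frac23\int\chi(y)\int|Z(z)\cdot\nu(y)|\,\big|w(y+z)-\operatorname{sign}(z\cdot\nu(y))\big|\,dz\,d|Dw|(y)\ge0.\tag{3.6}$$
If $\mathcal B(w)=0$, then the phases are complementary half-balls in $B_1(y)$ for $|Dw|$-almost every $y$, and hence for every $y\in\operatorname{supp}Dw$. The interfaces are therefore parallel planes at mutual distance at least $1$.

If also $g*w=0$, then (3.1) shows that a normal translation by $1$ changes the sign of $w$. So $w$ has the stated form. Conversely, both terms vanish for such $w$.

(b) First let $h$ be smooth and compactly supported. Let $w_t$ have the interfaces $y_1=j+\frac12+th_j(y')$. Expand the weighted area, and use
$$\mathcal Q(w_t)=\mathcal Q(V_0)+\int\Phi[V_0](w_t-V_0)+\mathcal Q(w_t-V_0).$$
Here $\Phi[V_0]\in C^1$, because $\int Q(y,z)\,dz'$ is continuous in $(y,z_1)$.

The coefficient of $t$ in $\mathcal B(w_t)$ is $-2\sum_j(-1)^j\int_{\Sigma_j}\sigma_j^0h_j$. It vanishes because $\mathcal B\ge0=\mathcal B(V_0)$. The coefficient of $t^2$ is $\mathrm{II}(h)$ without its last term.

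In (3.6), keep only the region between an interface and its tangent plane at $y$. Fatou's lemma then gives the inequality. It extends to general $h$ by density, since the coefficient of $t^2$ is continuous in the weighted $H^1$ norm.

(c) The second part of $\mathfrak m_h$ controls, in mean square over $y'$, the $L^2$ distance from $h_j$ to its tangent plane at $y'$ on the disc of radius $\frac12$. Comparing these planes on overlapping discs controls $h_j-l_j$ in $H^1$ on any given ball, for suitable affine functions $l_j$.

By (3.1), the first part of $\mathfrak m_h$ then controls $\mathcal C\eta_{(l_j)}$ against test functions. This measure has density $\pm(l_{j+1}-l_j)$ on the plane $y_1=j+1$. So the differences $l_{j+1}-l_j$ are controlled too. ∎

## 4. The local phase

Consider affine functions $\ell$ with $|\nabla\ell|=1$, modulo $\ell\sim\pm\ell+2j$ for $j\in\mathbb Z$. Let $|\ell-\tilde\ell|_x$ be the minimum of $|\ell(x)-\tilde\ell(x)|+|\nabla\ell-\nabla\tilde\ell|$ over representatives. Since $U'$ is bounded in $L^1(0,2)$,
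$$\int e^{-|y-x|}|U\circ\ell-U\circ\tilde\ell|\,dy\le C|\ell-\tilde\ell|_x .$$
Define
$$d(x)=\min_\ell\int e^{-|y-x|}|u-U\circ\ell|\,dy,\qquad d_0(x)=\min_\ell\|u-U\circ\ell\|_{L^1(B_3(x))}.$$

Let $\Psi$ be the smooth radial function with $\hat\Psi=c_U\,\hat\omega\,|k|\sin|k|/(|k|^2-\pi^2)$. It is supported in $\overline B_2$ by the Paley–Wiener theorem. Choose $c_U$, which has a finite nonzero limit as $p\to p_0$, so that $\Psi*(U\circ\ell)=\cos\pi\ell$. With $v=\Psi*u$, form the vector
$$\big(v,\ -\nabla v/\pi,\ (\nabla v\otimes\nabla v-v\nabla^2v)/\pi^2\big)(x).$$
The points $(\cos\pi\varphi,\ \nu\sin\pi\varphi,\ \nu\otimes\nu)$ form an embedded copy of $(\mathbb R/2\mathbb Z\times S^2)/\pm$. Let $(\varphi(x),\nu(x))$ be a nearest point to the vector above, chosen by a fixed Borel rule, and put
$$\ell_x(y)=\varphi(x)+\nu(x)\cdot(y-x).$$

If $u=U\circ\ell$, then $\ell_x=\ell$. In general, therefore, $|\ell_x-\ell|_x\le C\|u-U\circ\ell\|_{L^1(B_2(x))}$ for every $\ell$. We obtain
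$$d(x+z)\le e^{|z|}d(x),\qquad\int e^{-|y-x|}|u-U\circ\ell_x|\,dy\le Cd(x),\qquad|\ell_{x+z}-\ell_x|_{x+z}\le Ce^{|z|}d(x).\tag{4.1}$$
For a small constant $c_1$, the nearest-point map is smooth on $\{d<c_1\}$. There the local lifts satisfy
$$|\nabla\varphi-\nu|+|\nabla\nu|\le Cd.\tag{4.2}$$
On this set define the *strain* $S=\nu\cdot\nabla\varphi-1$. Let $\vartheta$ be a smooth function of $d$, equal to $1$ for $d\le c_1/4$ and to $0$ for $d\ge c_1/2$. Then $|1-\vartheta|+|\nabla\vartheta|\le Cd^2$.

For $|z|\le1$ we also have $|\ell_{x+z}-\ell_x|_x\le Cd_0(x)$. Chaining along a segment, with $N=\lceil|z|\rceil$, gives
$$\|u-U\circ\ell_x\|_{L^1(B_1(x+z))}\le C(1+|z|)\sum_{i=0}^Nd_0(x+iz/N).$$
By Minkowski's inequality,
$$\langle d^2\rangle\le C\langle d_0^2\rangle.\tag{4.3}$$

We need the linearization of the phase. Suppose $p\to p_0$, $t\to0$, and $(u-V)/t\to\eta_h$ locally as measures. Then $(\varphi-y_1,\nu-\mathbf e_1)/t$ converges in $C^2_{\rm loc}$ to a pair $(\dot\varphi[h],\dot\nu[h])$. These linear operators have smooth kernels of bounded range, and they commute with translations in $G=2\mathbb Z\times\mathbb R^2$. For a rigid displacement $l$,
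$$(\dot\varphi[l],\dot\nu[l])=(-l,-\nabla l).\tag{4.4}$$

The next lemma gives the elastic moduli. It is needed only for Theorem 1. Write $\omega_R=R^{-3}\omega(\cdot/R)$.

**Lemma 7.** *For every $\delta>0$ there are $R$ and a window such that, for every centre $x$ and every $h$,*
$$\int\chi\,d\mathfrak m_h\ge(1-\delta)\Big[2(\omega_R*\partial_1\dot\varphi[h])^2+\tfrac7{120}(\omega_R*\Delta\dot\varphi[h])^2\Big](x).$$

*Proof.* For each large $R$ choose a window with $\chi\ge(1-\frac\delta2)\omega_R+c\delta R^{-3}1_{B_{2R}}$. Take $R\to\infty$, with displacements $h$ such that $\int\chi\,d\mathfrak m_h\le1$. It suffices to show that the bracket has upper limit at most $(1-\frac\delta2)^{-1}$.

Give $G$ the Haar measure of unit density, and put $\bar h=\int_G\omega_R(z-x)\,h(\cdot+z)\,dz$. By Poisson summation, $\int_G\alpha(y-z)\,dz=1$. Hence
$$\int_G\omega_R(z-x)\alpha(y-z)\,dz=\omega_R(y-x)+O(R^{-4}).$$
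We have $\mathfrak m_h(B_{2R}(x))\le C_\delta R^3$. The Cauchy–Schwarz inequality now shows that $\mathfrak m_{\bar h}$ is locally bounded, that $\mathfrak m_{\bar h(\cdot+z)-\bar h}\to0$ locally for each $z\in G$, and that
$$\int\alpha\,d\mathfrak m_{\bar h}\le(1-\tfrac\delta2)^{-1}+O(1/R).$$
By Lemma 6(c) and (4.4), $|\partial_1\dot\varphi[h](y)|^2+|\Delta\dot\varphi[h](y)|^2\le C\mathfrak m_h(B_C(y))$. So the two convolutions in the bracket differ by $O(1/R)$ from $\int\alpha\,\partial_1\dot\varphi[\bar h]$ and $\int\alpha\,\Delta\dot\varphi[\bar h]$.

By Lemma 6(c), a subsequence of $\bar h$ converges weakly in $H^1_{\rm loc}$, modulo rigid displacements, to some $h^\infty$. All $G$-differences of $h^\infty$ are rigid. Hence, modulo a rigid displacement,
$$h_j^\infty=P|_{\Sigma_j}+(-1)^j\mathsf c,\qquad P(y)=\mathsf s\,y_1+\tfrac12\mathsf Hy'\cdot y',$$
with constants $\mathsf c,\mathsf s$ and a symmetric matrix $\mathsf H$. By (4.4), $\dot\varphi[h^\infty]+P$ is $G$-invariant. The bracket therefore tends to $2\mathsf s^2+\frac7{120}(\operatorname{tr}\mathsf H)^2$. By lower semicontinuity, it remains to bound this number by $\int\alpha\,d\mathfrak m_{h^\infty}$, which is the mean density of $\mathfrak m_{h^\infty}$.

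The surface part of that density is
$$\frac1{4\pi}\int_{|z'|<1}\frac{1-|z'|^2}{|z'|^3}(\mathsf Hz'\cdot z')^2dz'=\frac{(\operatorname{tr}\mathsf H)^2+2|\mathsf H|^2}{120}\ge\frac{(\operatorname{tr}\mathsf H)^2}{60}.$$

For the volume part, $\eta_{h^\infty}$ equals $-PU_0'$ plus a measure with frequencies in $2\pi\mathbb Z\,\mathbf e_1$. The Fourier coefficients of $U_0'$ have modulus $2$ and sit at $k\in\pi(2\mathbb Z+1)$. Write $M(|k|^2)=\cos(|k|/2)(1-\hat\alpha)/|k|^2$. At these frequencies $M=0$ and $|M'|=1/(4|k|^3)$.

The operator $-\Delta-k^2$ maps $Pe^{iky_1}$ to $-(2ik\mathsf s+\operatorname{tr}\mathsf H)e^{iky_1}$, and it annihilates the latter. By Parseval's identity, the volume part is at least
$$8\sum_{k\in\pi(2\mathbb Z+1)}4k^2\,\frac{4k^2\mathsf s^2+(\operatorname{tr}\mathsf H)^2}{16k^6}=2\mathsf s^2+\frac{(\operatorname{tr}\mathsf H)^2}{24}.$$
Here we used $\sum k^{-2}=\frac14$ and $\sum k^{-4}=\frac1{48}$. Finally, $\frac1{60}+\frac1{24}=\frac7{120}$. ∎

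## 5. Expansion about a lamella

Fix a centre $x$ and a reference lamella $V=U\circ\ell$. Choose coordinates in which $\ell=y_1$, and put $\eta=u-V$. Let $\varrho_j=\varrho(y_1-j-\frac12)$ be a smooth partition of unity. We take $\varrho$ even, nonnegative, supported in $(-\frac58,\frac58)$, and at least $\frac12$ on $[-\frac12,\frac12]$.

### The identity

Define
$$\sigma=\chi(b-\mu)+\tfrac\gamma8\Phi[V]+2\gamma\,\check g*(\chi\,g*V),\qquad\sigma_j=\sigma-\tfrac23\partial_{(j)}\chi .$$
Then
$$\mathcal F_x(u)-\mathcal F_x(V)=\int\chi\big(e_\varepsilon(u)-e_\varepsilon(V)-b\eta\big)+\int\sigma\eta+\frac\gamma8\mathcal Q(\eta)+\gamma\int\chi|g*\eta|^2.\tag{5.1}$$
By (3.3), $\int\sigma_j\,dx=0$.

The function $\sigma_j$ and its first derivatives in $(x,y)$ are $O(\chi)$, and
$$\sigma_j\to\chi b_0+\sigma_j^0\quad\text{in }C^1_{\rm loc}\text{ as a function of }(x,y).\tag{5.2}$$
For the term $\Phi[V]$, this follows from the weak convergence of the measures $U'$ and the continuity of $\int Q\,dz'$. For the last term, $g*V$ has fourth component $m$, and its first component has derivative $m-\mathcal CV$. So $g*V\to0$ in $W^{1,1}(0,2)$. This suffices because the projection of $|g|$ onto a line has bounded density.

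The limit in (5.2) vanishes on $\Sigma_j$ for every $x$. Put
$$c_j=\frac{\int\varrho_j\sigma_j\varpi_j\,dy_1}{\int\varrho_j\varpi_j\,dy_1},$$
and use Lemma 3 to solve $2VY_j-\varepsilon\partial_{(j)}Y_j=\varrho_j(\sigma_j-c_j)$. Integration by parts gives
$$\int\varrho_j\sigma_j\eta=\int Y_j(f_j-\eta^2)+\int\varrho_jc_j\eta.\tag{5.3}$$

The Modica–Mortola factorization and (2.1) give, for each $j$,
$$e_\varepsilon(u)-e_\varepsilon(V)-b\eta=\frac\varepsilon2|\nabla'u|^2+\frac{f_j^2}{2\varepsilon}+\frac{r_j}\varepsilon\eta^2+\partial_{(j)}B_j,$$
where $B_j=\Theta(u)-\Theta(V)+r_j\eta$. This flux has two further forms:
$$B_j=\varepsilon\eta\,\partial_{(j)}V-\Big(V+\frac\eta3\Big)\eta^2=\frac23(1+r_j)\eta+\frac\varepsilon6\partial_{(j)}(u^2-V^2)-\frac13uf_j .$$
Multiply the identity by $\chi\varrho_j$, sum over $j$, and integrate by parts. When the derivative falls on $\varrho_j$, use the first of these forms and $\sum\varrho_j'=0$. When it falls on $\chi$, use the second. Together with (5.1) and (5.3), this yields
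$$\mathcal F_x(u)=\mathcal F_x(V)+\int\mathcal L_x(y;\ell)\,dy+\mathcal R.\tag{5.4}$$

The first-order part is
$$\mathcal L_x=\sum_j(Y_j+uX_j)f_j+N_1\eta+N_2(u^2-V^2),$$
$$X_j=\tfrac13\varrho_j\partial_{(j)}\chi,\qquad N_1=\sum_j\varrho_j\big(c_j-\tfrac23r_j\partial_{(j)}\chi\big),\qquad N_2=\tfrac\varepsilon6\partial_1^2\chi .$$
The remainder is
$$\mathcal R=\mathcal X+\int\Pi\eta^2+\frac\gamma8\mathcal Q(\eta)+\gamma\int\chi|g*\eta|^2,$$
$$\mathcal X=\int\chi\Big(\frac\varepsilon2|\nabla'u|^2+\sum_j\varrho_j\frac{f_j^2}{2\varepsilon}\Big),\qquad\Pi=\sum_j\Big(\chi\varrho_j\frac{r_j}\varepsilon-Y_j+\chi\Big(V+\frac\eta3\Big)\partial_{(j)}\varrho_j\Big).$$

The construction commutes with isometries and does not depend on the representative of $\ell$. By Lemma 3, (2.3) and (5.2),
$$X_j,Y_j=O(\chi),\qquad N_1,N_2=o(1)\chi^{1/2},\tag{5.5}$$
and the same bounds hold for their first derivatives in $x$ and $y$. All four coefficients have integral zero in $x$. So, for fixed $u$, $y$ and $\ell$,
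$$\int\mathcal L_x(y;\ell)\,dx=0.\tag{5.6}$$
Finally, $|\Pi|\le C\chi\Upsilon_j$ on $I_j\times\mathbb R^2$. As $p\to p_0$ and $y$ tends to a point of $\Sigma_j$,
$$\Pi/\Upsilon_j\to\chi\partial_{(j)}b_0-\partial_{(j)}(\chi b_0+\sigma_j^0)=-\partial_{(j)}\sigma_j^0.\tag{5.7}$$

### The remainder

Now take $\ell=\ell_x$. Write $d=d(x)$ and $D^2=d^2+\mathcal X$. Sum (2.8) over unit boxes with weight $\chi$, and use (3.5) and (4.1). This gives
$$\int|\Pi|\eta^2+\iint|Q||\eta(y)\eta(y+z)|\le\delta\mathcal X+C_\delta d^2,\qquad\text{hence}\qquad D^2\le2\mathcal R+Cd^2.\tag{5.8}$$
The part of the two integrals with $|y-x|>R$ is at most $\delta\mathcal X+C_\delta e^{-R}d^2$.

From (2.4), (2.8) and the identity $f_j+f_{j\pm1}=2(u^2-V^2)$ we also get
$$\sum_j\int_{|y_1-j-\frac12|\le\frac34}\chi f_j^2\le C\varepsilon D^2,\qquad\int\chi\,e_\varepsilon(u)\le C(1+D^2).\tag{5.9}$$

**Lemma 8.** *Consider a sequence of $p\to p_0$, functions $u$ and centres $x$, with $d>0$ and $\mathcal R\le Cd^2$. Along a subsequence, one of the following holds.*

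*(a) $\lim d>0$ and $\liminf\mathcal R>0$.*

*(b) $d\to0$, $\eta/d\to\eta_h$ locally as measures for some $h$, and $\liminf\mathcal R/d^2\ge\int\chi\,d\mathfrak m_h$. If $\mathfrak m_h=0$, then also $d_0(x)/d\to0$.*

*Proof.* By symmetry we may assume that $\ell_x=y_1$ and that $x$ converges. By (5.8), $\mathcal X\le Cd^2$.

Suppose $\lim d>0$. By (5.9), $u$ converges in $L^1_{\rm loc}$ to a $\pm1$-valued function $w\in BV_{\rm loc}$, which is not of the form $U_0\circ\ell$. By Lemma 6(a), $\liminf\mathcal F_x(u)\ge\mathcal F^0(w)>0$. Also $\mathcal F_x(V)\to0$, and $\int\mathcal L_x\to0$ by (5.5) and (5.9). This gives (a).

Suppose $d\to0$. On each box, (2.8) and (2.7) give
$$\int_\square(A+\tau+H^2)\le Cd^2,\qquad\int_\square H^4\le Cd^4 .$$
By (2.6), $\bar s/d$ is bounded in $W^{1,1}\cap L^4$. So it converges in $L^2_{\rm loc}$ to a function that we call $(-1)^jh_j$. By (2.5), $s/d$ has the same limit, and $\zeta/d\to0$ in $L^2_{\rm loc}$. With (2.2), we obtain the local weak convergence of measures
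$$\eta/d\to\eta_h,\qquad|\eta|/d\to|\eta_h|,\qquad1_{I_j}\Upsilon_j\eta^2/d^2\to h_j^2\,\delta_{\Sigma_j}.$$

We pass to the limit in the four terms of $\mathcal R/d^2$.

1. Inequality (2.6) remains true if $\bar s$ and $\tau$ are defined by integrating only over $|y_1-j-\frac12|<\delta$. This does not change the limit of $\bar s/d$. The term $\sqrt{A\tau}/d$ tends to $0$ in $L^1_{\rm loc}$. Lower semicontinuity, followed by $\delta\to0$, gives
$$\liminf\mathcal X/d^2\ge\frac23\sum_j\int_{\Sigma_j}\chi|\nabla h_j|^2 .$$
With (2.8), this also shows that $h$ has finite weighted $H^1$ norm.

2. By (5.7) and the tail bound after (5.8), $\int\Pi\eta^2/d^2\to-\sum_j\int_{\Sigma_j}(\partial_{(j)}\sigma_j^0)h_j^2$.

3. We have $\mathcal Q(\eta)/d^2\to\mathcal Q(\eta_h)$. The tails are uniformly small, and so is the region near $z=0$, by (3.5). Elsewhere $Q$ is bounded, and its discontinuity set $\{|z|=1\}$ is null for $|\eta_h|\otimes|\eta_h|$.

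4. The last term is lower semicontinuous.

Thus $\liminf\mathcal R/d^2\ge\mathrm{II}(h)\ge\int\chi\,d\mathfrak m_h$.

If $\mathfrak m_h=0$, then $h$ is rigid by Lemma 6(c). Since the reference is $\ell_x$ itself, $\dot\varphi[h]$ and $\dot\nu[h]$ vanish at the limiting centre. By (4.4), $h=0$. Then $|\eta|/d\to0$ locally, so $d_0/d\to0$. ∎

## 6. Cancellation of the first-order terms

**Lemma 9.** *For periodic $u\in H^1_{\rm loc}$ with $|u|\le2$,*
$$\Big\langle\mathcal F_x(U\circ\ell_x)+\int\mathcal L_x(y;\ell_x)\,dy\Big\rangle_x=\beta\langle\vartheta S\rangle+o(1)\langle D^2\rangle .$$

*Proof.* **Step 1: elimination of $u$.** Put $\tilde x=x+z$ and
$$\mathcal L_{x,\tilde x}(\ell)=\int\omega(y-\tilde x)\,\mathcal L_x(y;\ell)\,dy .$$
By (5.6) and periodicity, $\langle\int\mathcal L_{x,\tilde x}(\ell_{\tilde x})\,dz\rangle_x=0$. Therefore
$$\Big\langle\int\mathcal L_x(y;\ell_x)\,dy\Big\rangle=\Big\langle\int\big[\mathcal L_{x,\tilde x}(\ell_x)-\mathcal L_{x,\tilde x}(\ell_{\tilde x})\big]dz\Big\rangle.\tag{6.1}$$
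Call a term *negligible* if it is at most $o(1)e^{-|z|}D(x)^2$. On the support of $\omega(\cdot-\tilde x)$ we have $\chi^{1/2}\le Ce^{-50|z|}$. This absorbs all the powers of $|z|$ and $e^{|z|}$ below.

Call $(x,z)$ *good* if $e^{|z|}d(x)<c_2$, for a small constant $c_2$. For any reference, $|f_j|\le\varepsilon|\nabla u|+|1-u^2|+C\varepsilon$ on the support of its coefficient. By (5.5) and (5.9), both terms in the bracket are at most $o(1)e^{-50|z|}(1+D(x))$. So they are negligible if $(x,z)$ is not good.

For a good pair, take nearby representatives $\ell=\ell_x$ and $\tilde\ell=\ell_{\tilde x}$. Put $\theta=|\ell-\tilde\ell|_{\tilde x}\le Ce^{|z|}d(x)$, and mark with a tilde the objects built from $\tilde\ell$. Changing $\ell$ to $\tilde\ell$ is equivalent to moving $x$ and $y$ by a rigid motion, through a distance $O(\theta(1+|z|))$. So each coefficient changes by at most $C\theta(1+|z|)$ times its bound in (5.5).

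We have
$$f_j-\tilde f_j=(-1)^j\varepsilon(\nu-\tilde\nu)\cdot\nabla u+\tilde r_j-r_j .$$
We treat the terms of the bracket in (6.1) as follows.

- The term $\big(Y_j-\tilde Y_j+u(X_j-\tilde X_j)\big)f_j$ is negligible by (5.9).
- The terms $(N_1-\tilde N_1)(u-\tilde V)$ and $(N_2-\tilde N_2)(u^2-\tilde V^2)$ are negligible by (4.1).
- Consider $\varepsilon(\tilde Y_j+u\tilde X_j)(\nu-\tilde\nu)\cdot\nabla u$. After integration by parts, its integral is Lipschitz in $u\in L^1(B_1(\tilde x))$, with constant $C\varepsilon\theta\chi$. So we may replace $u$ by $V$. The result is negligible because $(\nu-\tilde\nu)\cdot\nu=O(\theta^2)$.
- In $(\tilde Y_j+u\tilde X_j)(\tilde r_j-r_j)$ we may replace the first factor by $Y_j+VX_j$, because $|\tilde r_j-r_j|\le C\varepsilon\theta$ by (2.3).

What remains is
$$\int\omega(y-\tilde x)\Big[\sum_j(Y_j+VX_j)(\tilde r_j-r_j)+N_1(\tilde V-V)+N_2(\tilde V^2-V^2)\Big]dy.\tag{6.2}$$
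We linearize it in $\tilde\ell-\ell$. If $\kappa$ is supported in $B_1(\tilde x)$ and $P$ is a function of one variable, then
$$\int\kappa\,(P\circ\tilde\ell-P\circ\ell)=\int\kappa\,P'(\ell)(\tilde\ell-\ell)+O(\theta^2)\min\big(\|\kappa\|_{W^{1,\infty}}\|P'\|_1,\ \|\kappa\|_{W^{1,1}}\|P'\|_\infty\big),$$
where the norms of $P'$ are taken over the relevant bounded interval. To see this, differentiate along $\ell+t(\tilde\ell-\ell)$, and carry this function to $\ell$ by an affine change of variables.

Use the second bound for the terms with $r_j$, and the first for the others. Up to negligible terms, (6.2) equals $\mathcal K_{x,\tilde x,\ell}[\tilde\ell-\ell]$, where for affine functions $l$
$$\mathcal K_{x,\tilde x,\ell}[l]=\int\omega(y-\tilde x)\Big[\sum_j(Y_j+VX_j)\partial_1r_j+(N_1+2N_2V)\partial_1V\Big]l(y)\,dy .$$

**Step 2: reduction to a local expression.** The form $\mathcal K$ and its derivatives in $x$ and $\tilde x$ have size $o(1)e^{-50|z|}$. By covariance under rigid motions, $\mathcal K$ is also Lipschitz in $\ell$, with an extra factor $1+|z|$.

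For a good pair, the segment $[x,\tilde x]$ lies in $\{\vartheta=1\}$, and
$$\tilde\ell-\ell=\int_0^1\partial_z\ell_{x+tz}\,dt,\qquad\partial_z\ell_x(y)=z\cdot(\nabla\varphi-\nu)(x)+\big((z\cdot\nabla)\nu\big)(x)\cdot(y-x).$$
With negligible error, we replace the subscript $\ell$ of $\mathcal K$ by $\ell_{x+tz}$, insert the factor $\vartheta(x+tz)$, and restore the pairs that are not good. Then we translate $x+tz$ to $x$. Up to $o(1)\langle D^2\rangle$, the quantity (6.1) becomes
$$\Big\langle\vartheta(x)\int\!\!\int_0^1\mathcal K_{x-tz,\ x+(1-t)z,\ \ell_x}[\partial_z\ell_x]\,dt\,dz\Big\rangle .$$

The double integral is linear in $(\nabla\varphi-\nu,\nabla\nu)(x)$, and its coefficients depend only on $(\varphi,\nu)(x)$. It is invariant under orthogonal maps that fix $\nu$. The only invariant linear forms are combinations of $S$ and $\operatorname{div}\nu$. Also, $\mathcal F_x(U\circ\ell_x)$ is an $o(1)$ function of $\varphi(x)$. So the left side of the lemma equals
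$$\big\langle\vartheta\,[a_0(\varphi)+a_1(\varphi)S+a_2(\varphi)\operatorname{div}\nu]\big\rangle+o(1)\langle D^2\rangle.\tag{6.3}$$
The functions $a_i$ are continuous, $2$-periodic, uniformly $o(1)$, and independent of $u$ and of the torus. By the symmetry $\ell\to-\ell$, the functions $a_0,a_1$ are even and $a_2$ is odd.

**Step 3: identification of the coefficients.** Steps 1 and 2 used only the properties (4.1) and (4.2) of the triple $(\varphi,\nu,d)$.

Fix $p$ and a smooth $2$-periodic function $\kappa$. Let $\varphi_t$ be the inverse of $s\mapsto s+t\int_0^s\kappa$. Apply (5.4) and (6.3) to $u_t=U(\varphi_t(y_1))$, with the triple $(\varphi_t,\mathbf e_1,C|t|)$. Since $p$ is fixed, $\mathcal R$ and $D^2$ are $O(t^2)$. Denoting means over a period by bars, we get
$$F(u_t)-F(U)=\frac{\overline{a_0}+t\,\overline{(a_0-a_1)\kappa}}{1+t\bar\kappa}+O(t^2).$$

On the other hand, the double zeros in (3.2) show that $F$ and $E-\mu_0\langle\cdot\rangle$ have the same derivative along $u_t$ at $t=0$. By the Euler–Lagrange equation, this derivative is $-\beta\bar\kappa$. Hence $\overline{a_0}=0$ and $a_1=a_0+\beta$.

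**Step 4: divergence structure.** Let $P_1$ be the odd periodic primitive of $a_0$. Let $P_2$ be the even periodic primitive of $a_2-P_1$ with $P_2(0)=0$. Both are $o(1)$. The bracket in (6.3) equals
$$\beta S+\operatorname{div}(P_1(\varphi)\nu)+P_2'(\varphi)\operatorname{div}\nu .$$
Let $\mathbf w=\nu\operatorname{div}\nu-(\nu\cdot\nabla)\nu$ be the saddle-splay field of liquid crystal theory. It satisfies $\nu\cdot\mathbf w=\operatorname{div}\nu$ and $\operatorname{div}\mathbf w=(\operatorname{div}\nu)^2-\operatorname{tr}\big((\nabla\nu)^2\big)$. By (4.2),
$$P_2'(\varphi)\operatorname{div}\nu=\operatorname{div}(P_2(\varphi)\mathbf w)+o(1)d^2 .$$
The field $P_1(\varphi)\nu+P_2(\varphi)\mathbf w$ is $o(1)$ and does not depend on the local lift. Since $|\nabla\vartheta|\le Cd^2$, its divergence contributes $o(1)\langle d^2\rangle$ to (6.3). ∎

## 7. The stability estimate and Theorem 2

For a general competitor $u$, we define $d$ and $\varphi$ from its truncation $\bar u$.

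**Proposition 10.** *Let $\varepsilon\ge0$, let $p$ be close to $p_0$, and let $u$ have mean $m$ on any three-dimensional torus.*

*(i) We have*
$$E(u)-E(U)\ge\beta\langle\vartheta S\rangle+c\langle d^2\rangle+\langle(u-\bar u)^2\rangle .$$

*(ii) For each small $\delta>0$ there are $R$ and $c_\delta>0$ with the following property. Suppose $|p-p_0|<c_\delta$ and $\sup d<c_\delta$. Lift $\varphi$ to $\mathbb R^3$, and put $\bar\varphi=\omega_R*\varphi$ and $\bar S=\frac12(|\nabla\bar\varphi|^2-1)$. Then*
$$E(u)-E(U)\ge\Big\langle\beta\bar S+(2-\delta)\bar S^2+\tfrac1{18}(\Delta\bar\varphi)^2+c_\delta d^2\Big\rangle .$$

*Proof.* Let $\varepsilon>0$. Arguing by contradiction, Lemma 8 gives two uniform statements. First, $\mathcal R\ge-o(1)d^2$ everywhere. Second, for each $\kappa>0$ and $p$ close to $p_0$, we have $\mathcal R\ge c_\kappa d^2$ wherever $d_0\ge\kappa d$.

For small $\kappa$, (4.3) and $d_0\le Cd$ imply $\langle d^2\rangle\le C\langle d^21_{\{d_0\ge\kappa d\}}\rangle$. So $\langle\mathcal R\rangle\ge c\langle d^2\rangle$. By (5.8), also $\langle\mathcal R\rangle\ge c\langle D^2\rangle$. Now (5.4) and Lemma 9 give
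$$F(\bar u)-F(U)\ge\beta\langle\vartheta S\rangle+(1-o(1))\langle\mathcal R\rangle.\tag{7.1}$$
With (3.4), this proves (i).

For (ii), use the window of Lemma 7 with $\delta/8$ in place of $\delta$. The linearization of $S$ is $\partial_1\dot\varphi$. So Lemmas 7 and 8 give, again by contradiction,
$$\mathcal R\ge(1-\tfrac\delta8)\Big[2(\omega_R*S)^2+\tfrac7{120}(\Delta\bar\varphi)^2\Big]-o(1)d^2$$
as $p\to p_0$ and $\sup d\to0$. By (4.1) and (4.2), $\bar S=\omega_R*S+O(d^2)$.

In (7.1), reserve a fraction $\delta/8$ of $\langle\mathcal R\rangle\ge c\langle d^2\rangle$. This absorbs the errors $o(1)d^2$, $O(\beta d^2)$ and $O(d^3)$. Since $\frac7{120}>\frac1{18}$, (ii) follows.

For $\varepsilon=0$, apply these inequalities to a recovery sequence with mean $m$, keeping $m$ and $\gamma$ fixed. The profiles and their energies converge to the sharp ones. The stress $\beta=\langle\varepsilon U'^2\rangle-2\gamma\langle\phi'^2\rangle$ converges to the sharp stress, by equipartition of energy. The terms involving $d$ and $\varphi$ are continuous under $L^1$ convergence. ∎

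*Proof of Theorem 2.* As $(\varepsilon,m)\to0$, we have $E_{\rm lam}(L)\to\frac4{3L}+\frac23L^2$ uniformly on $[0.9,1.1]$. So $L_*\to1$, and $L_*$ is an interior minimum. Rescale by $L_*$ and take $U_*$ as the reference. Then $\beta=0$, and Proposition 10(i) gives the theorem. ∎

## 8. Incommensurate tori: proof of Theorem 1

In this section, norms refer to the normalized measure on $\mathbb T$, and $\|\cdot\|=\|\cdot\|_2$. The following lemma turns a gap in the spectrum of the torus into an anisotropic Sobolev inequality.

**Lemma 11.** *Let $n\in\{2,3\}$, $\pi\xi\in\Gamma^*$ and $\frac12\le|\xi|\le2$. Let $\theta\ge1$ and $0<\lambda\le1/\theta$. Suppose that some open interval of length $\lambda$ inside $[|\xi|^2,|\xi|^2+\theta\lambda]$ contains no value $|k|^2/\pi^2$ with $k\in\Gamma^*$. Then, for smooth $\psi$ on $\mathbb T$,*
$$\|\nabla\psi\|_4^2\le\frac C\lambda\|\Delta\psi\|\big(\|\xi\cdot\nabla\psi\|+\theta\|\Delta\psi\|\big),$$
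*where $C$ is an absolute constant.*

*Proof.* Put $M(k)=|\xi\cdot k|+\theta|k|^2$. Let $k\in\Gamma^*\setminus\{0\}$, with its sign chosen so that $\xi\cdot k\ge0$. The increasing sequence $|\xi+ik/\pi|^2$, $i=0,1,\dots$, must jump over the interval. It does so from an index with $i^2|k|^2\le\pi^2\theta\lambda$. Hence
$$\lambda\le C\big(|\xi\cdot k|+|k|^2+\sqrt{\theta\lambda}\,|k|\big),\qquad\text{so}\qquad M(k)\ge c\lambda .$$

Consequently, a box with side $c\lambda$ along $\xi$ and sides $c\sqrt{\lambda/\theta}$ across $\xi$ contains at most one point of $\Gamma^*$. For dyadic $N$, put $T_N=\max(\lambda,\theta N^2)$. Lattice points with $|k|\asymp N$ have $M(k)\ge cT_N$. At most $C(T/\lambda)(T_N/\lambda)$ of them have $M(k)\le T$. Summing over dyadic $T$ gives
$$\sum_{|k|\asymp N}M(k)^{-2}\le C\lambda^{-2}.$$
So the Littlewood–Paley pieces of $\psi$ satisfy
$$\|\nabla\psi_N\|_4^2\le\|\nabla\psi_N\|_\infty\|\nabla\psi_N\|\le C\lambda^{-1}\|M\hat\psi_N\|_{\ell^2}\|\Delta\psi_N\| .$$
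The Littlewood–Paley inequality gives $\|\nabla\psi\|_4^2\le C\sum_N\|\nabla\psi_N\|_4^2$. Its constant is independent of $\Gamma$, by transference of multipliers from $\mathbb R^n$ [Gr]. The Cauchy–Schwarz inequality completes the proof. ∎

Take any sequence with $(\varepsilon,m)\to0$, tori whose shortest period tends to infinity, and minimizers $u$. It suffices to show that $u$ is eventually a lamella, with half-period tending to $1$. If $n=2$, we apply Proposition 10 after adding a dummy variable. The functions $d$ and $\varphi$ do not depend on that variable.

**Step 1: the phase is globally defined.** Rescale by $L_*$, so that the reference has $\beta=0$. Put
$$t(k)=\tfrac12\big(|k|^2/\pi^2-1\big),\qquad\lambda=\min_{k\in\Gamma^*}|t(k)| .$$
Take a reduced basis of $\Gamma$, with lengths $\Lambda_1\le\dots\le\Lambda_n$. The dual basis has lengths at most $C/\Lambda_i$. In suitable Gram–Schmidt coordinates, once $k_1,\dots,k_{i-1}$ are fixed, the coordinate $k_i$ of a point of $\Gamma^*$ runs through an arithmetic progression of step at most $C/\Lambda_i$.

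We can thus choose the $k_i$ successively so that $R_i=\pi^2-k_1^2-\dots-k_i^2$ satisfies $R_i\asymp\sqrt{R_{i-1}}/\Lambda_i$. This gives
$$\lambda\le C\Lambda_1^{-1/2}\Lambda_2^{-1}\quad(n=2),\qquad\lambda\le C\Lambda_1^{-1/4}\Lambda_2^{-1/2}\Lambda_3^{-1}\quad(n=3).$$
In both cases $\lambda^2|\mathbb T|\to0$ and $\lambda\Lambda_n\to0$.

Minimality, Lemma 5 and Proposition 10(i) give
$$c\langle d^2\rangle\le E(u)-E(U)\le3\lambda^2.\tag{8.1}$$
If $\lambda=0$ we are done, so assume $\lambda>0$. Since $\int_{\mathbb T}d^2\to0$, (4.1) gives $\sup d\to0$. Thus $(\varphi,\nu)$ lifts smoothly to $\mathbb R^n$.

Translation by a basis vector $v$ of $\Gamma$ either preserves or reverses $\nu$. It preserves $\nu$, because $\|\nu(\cdot+v)-\nu\|\le C\Lambda_n\lambda\to0$ by (4.2) and (8.1). Therefore
$$\varphi=\xi\cdot y+\text{(a periodic function)},\qquad\pi\xi\in\Gamma^* .$$
By Poincaré's inequality, $|\xi|\to1$.

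We will use two reference lamellae. The *first* is the present one. The *second* is a lamella with wave vector $\pi\xi$, and for it we rescale so that $|\xi|=1$. The two scalings differ by a factor $1+o(1)$, and both profiles tend to $U_0$. So $\sup d\to0$ for the second reference as well. The two phases are uniformly close, and hence have the same increments along $\Gamma$.

**Step 2: bending is small compared with strain.** This step applies to either reference, with $t(k)$ and $\xi$ measured in its units. Fix a small $\delta$ and work far along the sequence. From now on, constants $C$ do not depend on $\delta$. By minimality and Lemma 5,
$$E(u)-E(U)\le\beta\,t(k)+(2+\delta)\,t(k)^2\qquad\text{for all }k\in\Gamma^*.\tag{8.2}$$
For values $t(k)$ outside the range of Lemma 5, this holds because $\beta\to0$ and the left side is at most $o(1)$.

Write $\bar\varphi=\xi\cdot y+\psi$ and $e^{i\pi\bar\varphi}=\sum_{k\in\Gamma^*}w_ke^{ik\cdot y}$. From
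$$(-\Delta-\pi^2)e^{i\pi\bar\varphi}=(2\pi^2\bar S-i\pi\Delta\psi)e^{i\pi\bar\varphi}$$
we obtain
$$\sum|w_k|^2=1,\qquad\sum t(k)|w_k|^2=\langle\bar S\rangle,\qquad\sum t(k)^2|w_k|^2=\|\bar S\|^2+\frac{\|\Delta\psi\|^2}{4\pi^2}.$$
Average (8.2) with the weights $|w_k|^2$, and compare with Proposition 10(ii). The stress terms cancel, leaving
$$\Big(\frac1{18}-\frac{2+\delta}{4\pi^2}\Big)\|\Delta\psi\|^2\le2\delta\|\bar S\|^2 .$$
Since $2\pi^2>18$, we get $\|\Delta\psi\|\le C\sqrt\delta\,\|\bar S\|$.

Next, we have
$$\bar S=t(\pi\xi)+\xi\cdot\nabla\psi+\tfrac12|\nabla\psi|^2.\tag{8.3}$$
Removing means gives $\|\xi\cdot\nabla\psi\|\le\|\bar S\|+\|\nabla\psi\|_4^2$.

Suppose now that Lemma 11 applies and that $\|\bar S\|\le C\lambda$. Then $\|\Delta\psi\|/\lambda\le C\sqrt\delta$, so the term $\|\nabla\psi\|_4^2$ can be absorbed on the left of that lemma. We obtain
$$\|\nabla\psi\|_4^2\le C\sqrt\delta\;\theta\,\lambda^{-1}\|\bar S\|^2.\tag{8.4}$$

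**Step 3: the wave vector is nearly optimal.** Use the first reference, and put $t_\xi=t(\pi\xi)$. By the definition of $\lambda$, we have $|t_\xi|\ge\lambda$. We claim that $|t_\xi|\le3\lambda$.

By (8.1) and Proposition 10(ii), $\|\bar S\|\le2\lambda$. Averaging (8.3) gives
$$\big|t_\xi+\tfrac12\|\nabla\psi\|^2\big|\le2\lambda .$$
This proves the claim if $t_\xi>0$.

If $t_\xi<0$, Lemma 11 applies with the interval $(1-2\lambda,1-\lambda)$ and $\theta=2|t_\xi|/\lambda$. Then (8.4) gives $|t_\xi|\le2\lambda+C\sqrt\delta\,|t_\xi|$. The claim follows for small $\delta$.

**Step 4: the minimizer is flat.** Pass to the second reference, keeping the numbers $\lambda$ and $t_\xi$ from Step 3. This reference is admissible on $\mathbb T$, so $E(u)\le E(U)$. Proposition 10(ii) and (8.3) give
$$\|\bar S\|^2+c_\delta\|d\|^2\le-\beta\langle\bar S\rangle=-\tfrac\beta2\|\nabla\psi\|^2.\tag{8.5}$$

*Suppose $t_\xi>0$.* In the present units, the optimal lamella $U_*$ has half-period larger than $1$ and energy at most $E(U)$. Apply Proposition 10(i) to it, on a torus that it fits. Its director $\nu$ is constant, $\vartheta=1$, and its phase increases by $2$ over one period. So $\langle S\rangle<0$, and hence $\beta\ge0$. By (8.5), $d\equiv0$ for $u$.

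*Suppose $t_\xi<0$.* By Step 3 and Lemma 5 for the first reference, $E(U)$ exceeds the optimal lamellar energy by at most $C\lambda^2$. Lemma 5 for the second reference, with $t=-\beta/6$, lowers the energy by at least $\beta^2/12$. Therefore $|\beta|\le C\lambda$, and (8.5) gives $\|\bar S\|\le C\lambda$.

Since $-3\lambda\le t_\xi\le-\lambda$, Lemma 11 applies in the present units with $\theta=6$. By (8.5) and (8.4),
$$\|\bar S\|^2+c_\delta\|d\|^2\le C\lambda\|\nabla\psi\|^2\le C\sqrt\delta\,\|\bar S\|^2 .$$
For small $\delta$, this again forces $d\equiv0$.

In both cases $\bar u$ is a lamella. Since $|U|<2$, we have $u=\bar u$. Every lamella with wave vector in $\Gamma^*\setminus\{0\}$ is admissible, so the formula for the minimum follows. This proves Theorem 1. ∎

*Proof of the Corollary.* Put $u=2\cdot1_A-1$. The functional equals $\frac34E_{0,\gamma/3}(u)$, and (1.1) reduces it to Theorem 1 on a torus of side $(\gamma/24)^{1/3}$. For $L\in[0.9,1.1]$ and small $|m|$, the sharp profile has one jump per half-period. So every minimizer is one of the stated sets. Such a set has perimeter $2|a|$ and squared $H^{-1}$ norm $M^2(1-M)^2/(12|a|^2)$. ∎
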